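\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\sc Proof:}\ }
\newcommand{\done}{\hfill$\Box$\medskip}

\begin{document}
\begin{center}
{\large\bf The Trace of Planar Random Walk is Almost Hamiltonian}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{2ex}

\noindent{\bf Abstract.}
We determine how much of the trace of a planar random walk or Brownian motion can be covered by one self-avoiding path that stays in the trace. For the $n$-step simple random walk on $\Z^2$, the longest such path passes through a proportion $1-o(1)$ of the visited sites, so its length is asymptotic to $\pi n/\log n$ in probability. For planar Brownian motion run for unit time, a.s.\ for every $\eps>0$ the trace contains a Jordan arc on which the motion spends time greater than $1-\eps$.

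\section{Introduction}

How large can a self-avoiding path inside the planar Brownian trace be? Burdzy (1995) took up this problem and proved that the trace a.s.\ contains a Jordan arc of Hausdorff dimension $2$; he also pointed out that his proof gives considerably more than the dimension. The sharp form of the problem asks what {\em proportion\/} of the trace can be placed on a single arc. For random walk, it asks for the asymptotic length of the longest self-avoiding path in the trace. To our knowledge neither question has been answered.

The familiar way to extract a self-avoiding path loses nearly everything. Chronological loop-erasure of a planar walk has growth exponent $5/4$ (Kenyon 2000), and its Brownian counterpart is an arc of dimension $5/4$ (Zhan 2012). There is also a geometric obstacle to doing much better. The Brownian trace has cut points (Burdzy 1989), so it has bottlenecks on all scales, and an arc can pass through a cut point only once.

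\medskip
\noindent{\bf Definitions.}
A {\bf path} is a continuous map on a compact interval, and an {\bf arc} is the image of an injective path. Let $B$ be planar Brownian motion and $X=B[0,1]$. Let $G_n$ be the graph formed by the sites and edges used in the first $n$ steps of simple random walk on $\Z^2$. Denote by $R_n$ the number of its vertices, and by $L_n$ the largest number of vertices on a self-avoiding path in $G_n$.

\medskip
Clearly $L_n\le R_n$, and $R_n\log n/n\to\pi$ in probability by Dvoretzky and Erd\H{o}s (1951). It turns out that the trivial bound is the truth, in both settings.

\begin{thm}\label{thm:main}
{\rm (a)} Almost surely, for every $\eps>0$ there is an arc $\Gamma\subset X$ such that $\{t\in[0,1]: B(t)\in\Gamma\}$ has Lebesgue measure greater than $1-\eps$.

\noindent{\rm (b)} As $n\to\infty$, we have $L_n/R_n\to1$ in probability. Consequently $L_n\log n/n\to\pi$ in probability.
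\end{thm}

The proof has a local and a global part. Near a typical point of the trace, the holes are so small that a curve of positive area, of the kind built by Osgood (1903), can be pushed into the trace. This alone gives an arc with some positive occupation time, and in view of Burdzy's work we claim no novelty for that. The main task is to string almost all of these local arcs together, through regions where the trace is thin. The Brownian path already visits them all and uses each bottleneck once, but it meets itself elsewhere. Those meetings are removed by the following lemma.

\begin{lem}\label{lem:uncross}
Almost surely the following holds. Let $A_1,\dots,A_M$ be arcs in $X$, with $A_i$ running from $a_i$ to $b_i$, and let $Z$ be the set of points that lie on more than one of them. Suppose that $Z$ is totally disconnected, contains none of the $a_i,b_i$, and consists of multiple points of $B|_{[0,1]}$. Then for every $\eta>0$ there are $M$ pairwise disjoint arcs in $X$ such that
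\begin{itemize}
\item[(i)] their union coincides with $\bigcup_i A_i$ outside the $\eta$-neighborhood of $Z$;
\item[(ii)] their endpoints are the points $a_i,b_i$, and together with the abstract edges $b_1a_2,\dots,b_{M-1}a_M$ they form a single path from $a_1$ to $b_M$.
\end{itemize}
\end{lem}

\noindent{\bf Remark.}
The new arcs may pair the endpoints differently from the old ones. Condition (ii) says that no cycle is split off in the process. The lemma is proved in Section 3.

\section{Proof of Theorem 1.1}

Fix $\kappa\in(0,1/10)$. Let $k$ be an integer which is large in terms of $\kappa$, and put $\rho=2^{-k}$. The constants $c,C$ may depend on $\kappa$, but not on $k$ or $n$. We write $D(x,r)$ for a closed disc.

The walk is rescaled to the lattice of mesh $m_n=\sqrt{2/n}$. Thus $B_n(t)$ denotes its position at time $nt$, interpolated linearly, and $X_n=B_n[0,1]$. We always take $n$ large in terms of $\kappa$ and $k$. Set
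\[
\varphi(r)=r\,\bigl(\log_2(1/r)\bigr)^{-400},\qquad h=\varphi(4\rho),\qquad r_n=m_n(\log n)^{500}.
\]

\noindent{\bf Definitions.}
A {\bf hole} of a compact set is a component of its complement. A point $x\in X$ is {\bf good} if, for every $r\le4\rho$, each hole of $X$ that meets $D(x,r)$ has diameter at most $\varphi(r)$. A site $x\in X_n$ is {\bf good} if the same holds for the holes of $X_n$ and all $r\in[r_n,4\rho]$, and in addition $X_n$ contains every lattice edge in $D(x,10r_n)$.

\medskip
The next estimate is of a standard type; compare Lawler (1993).

\begin{lem}\label{lem:good}
For $t\in[\kappa,1-\kappa]$, the probability that $B(t)$ is not good is at most $Ck^{-1/3}$. The same holds for $B_n(t)$ when $nt$ is an integer.
\end{lem}

\pf
Let $x=B(t)$, let $r=2^{-l}$ with $l\ge k-2$, and put $\eta=\varphi(r/2)/4$. Cover $D(x,r)$ by $Cl^{800}$ discs $D(y,\eta)$ with $y\in D(x,r)$. If each of them is surrounded by a closed curve in $X\cap D(y,2\eta)$, then every hole meeting $D(x,r)$ has diameter at most $\varphi(r/2)$.

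Follow $B$ forward from time $t$. A trial starts when it is in $D(x,r)$ and ends when it leaves $D(x,4r)$. Given the past, a trial produces the curve required for a given $y$ with probability at least $c/\log(r/\eta)\ge c/\log l$. Hence the first $N=\lceil l^{1/3}\rceil$ trials produce all the curves, except with probability $Cl^{800}\exp(-cN/\log l)$.

Between two trials, $B$ leaves $D(x,\sqrt r)$ with probability at most $C/l$. It stays in that disc for time $\kappa$ with probability at most $Cr$. Therefore $B[t,t+\kappa]$ fails to contain all the curves with probability at most $Cl^{-2/3}$. The same is true, independently, of $B[t-\kappa,t]$. Summing $Cl^{-4/3}$ over $l\ge k-2$ proves the first claim.

For the walk only radii $r\ge r_n$ are needed. Then $\eta/m_n$ is large, and the same hitting estimates hold (see Lawler and Limic 2010). Finally, let $r=2^{-l}$ be the least dyadic radius above $10r_n$. The disc $D(x,r)$ contains at most $Cl^{1000}$ edges, and a trial traverses a given one with probability at least $c/\log(r/m_n)\ge c/\log l$. The argument above therefore covers the edges too.
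\done

\noindent{\bf Definitions.}
Tile the plane by squares of side $\rho$. In each tile, the concentric closed square of side $(1-\kappa)\rho$ is called a {\bf box}, and that of side $(1-2\kappa)\rho$ is its {\bf core}. The {\bf ports} of a square are the midpoints of its left and right sides. Put
\[
\delta_0=\rho k^{-1},\qquad \delta_1=\rho k^{-60},\qquad \delta_2=\rho k^{-61},\qquad \delta_3=\rho k^{-300},
\]
so that $h\ll\delta_3\ll\delta_2\ll\delta_1\ll\delta_0\ll\kappa\rho$.

A box $Q$ is {\bf irregular} if, for some $y\in\partial Q$ and some $(\delta,\delta')\in\{(\delta_1,\delta_0),(\delta_3,\delta_2)\}$, there are two subintervals of $[0,1]$ with disjoint interiors, during each of which $B$ avoids the interior of $Q$ and meets both $D(y,\delta)$ and $\partial D(y,\delta')$. A box is {\bf active} if it contains a good point of $X$ and is not irregular.

\begin{lem}\label{lem:regular}
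The expected time that $B|_{[0,1]}$ spends in irregular boxes is at most $Ck^{-2}$.
\end{lem}

\pf
Fix $Q$ and $(\delta,\delta')$. After replacing the radii by $2\delta$ and $\delta'/2$, we may restrict $y$ to a set of $C\rho/\delta$ points of $\partial Q$. Fix such a $y$; all circles below are centered there.

An outward trial starts whenever $B$ reaches radius $4\delta$ after a visit to $D(y,2\delta)$. It succeeds if $B$ then reaches radius $\delta'/2$ before entering the interior of $Q$. An inward trial starts whenever $B$ reaches radius $\delta'/4$ after a visit to radius $\delta'/2$. It succeeds if $B$ then reaches radius $2\delta$ before entering the interior of $Q$ or returning to radius $\delta'/2$. Irregularity at $y$ requires two successful trials, the second starting after the first has ended.

Since $Q$ contains a quarter of $D(y,\delta')$, a successful trial stays in a wedge of angle $3\pi/2$. Given the past, this has probability at most $C(\delta/\delta')^{2/3}$. The waiting times between trials of one type are independent, and each exceeds $1$ with probability at least $c/k$. So there are at most $k^3$ trials by time $1$, except with probability $Ce^{-ck^2}$. For both choices of $(\delta,\delta')$ we obtain the bound
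\[
C\,\frac{\rho}{\delta}\Bigl(k^6(\delta/\delta')^{4/3}+e^{-ck^2}\Bigr)\le Ck^{-10},
\]
so $Q$ is irregular with probability at most $Ck^{-10}$.

From any starting point, the time spent in $Q$ has mean at most $Ck\rho^2$. By the Markov property its second moment is at most $Ck^2\rho^4$. Apply the Cauchy--Schwarz inequality to each of the $Ck^2\rho^{-2}$ boxes that meet $D(0,k)$. The other boxes contribute at most $Ce^{-ck^2}$.
\done

We shall also use two deterministic facts. The second is the classical device for making an Euler trail non-crossing.

\begin{lem}\label{lem:push}
Let $W$ be $X$ or $X_n$, and let $\alpha$ be a path with nowhere dense image that meets only bounded holes of $W$. Then $\alpha$ can be {\bf pushed into} $W$: there is a path $g$ in $W$ with $g(t)=\alpha(t)$ when $\alpha(t)\in W$, and $|g(t)-\alpha(t)|\le{\rm diam}\,H$ when $\alpha(t)$ lies in a hole $H$.
\end{lem}

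\pf
The set $W$ is a locally connected continuum. Hence each bounded hole $H$ is simply connected with locally connected boundary, and only finitely many holes exceed any given diameter (Whyburn 1942, Chapter VI). Take a conformal map $f$ of the unit disc onto $H$ with $f(0)$ not on $\alpha$. By Carath\'eodory's theorem, $f$ extends continuously to the closed disc. Replace each point $f(z)\in H$ of $\alpha$ by $f(z/|z|)$. The displacement tends to $0$ at $\partial H$, so the path remains continuous. Treating the holes one at a time gives a uniformly convergent sequence of paths.
\done

\begin{lem}\label{lem:chords}
Consider a finite graph which is a simple path. Suppose that some pairwise disjoint edges, called chords, have their endpoints placed at distinct points of a circle. Then the chords can be replaced by a non-crossing pairing of the same points so that the graph is still a single path with the same ends. Moreover, for every division of the circle into two intervals, the number of chords joining them does not increase.
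\end{lem}

\pf
Suppose that the chords $ab$ and $a'b'$ cross, and that the path visits $a,b,a',b'$ in this order. Replace them by $aa'$ and $bb'$. This reverses the part of the path between $b$ and $a'$. If an interval contains one or three of the four points, exactly one of the two chords leaves it, both before and after the change. If it contains two of the points, both old chords left it. The total Euclidean length of the chords decreases, so the procedure terminates.
\done

The global part of the proof is the next proposition. Put $w_0=\kappa(1-2\kappa)\rho/12$.

\begin{prop}\label{prop:links}
Almost surely, the cores of the active boxes can be listed as $S_1,\dots,S_m$, and the two ports of $S_i$ can be named $p_i^-$ and $p_i^+$, so that $X$ contains pairwise disjoint paths $\lambda_1,\dots,\lambda_{m-1}$ with the following properties.
\begin{itemize}
\item[(i)] The path $\lambda_i$ runs from $D(p_i^+,h)$ to $D(p_{i+1}^-,h)$.
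\item[(ii)] Every point of $\lambda_i$ within $10h$ of $S_1\cup\dots\cup S_m$ is within $w_0/2$ of $p_i^+$ or of $p_{i+1}^-$.
\end{itemize}
\end{prop}

It may help to regard the active boxes as the vertices of a graph, and the passages of $B$ between them as its edges. The Brownian path is then an Euler trail. Lemma \ref{lem:uncross} makes the edges disjoint, and inside each box there is enough room to keep the different visits of the trail apart.

\medskip
\noindent{\sc Proof of Proposition \ref{prop:links}:}
For rational $s<t$, use measurable selection to choose an arc $A_{s,t}\subset B[s,t]$ from $B(s)$ to $B(t)$, as a function of $B|_{[0,t]}$. Points are polar, so after time $t$ the motion a.s.\ misses a countable dense subset of this arc. Hence a.s.
\begin{equation}\label{eq:td}
A_{s,t}\cap A_{s',t'}\ \mbox{ is totally disconnected for all rational } s<t<s'<t'.
\end{equation}

We may assume that there are at least two active boxes. A {\em transit\/} is a piece $B[u,v]$, with $[u,v]\subset[0,1]$, that begins and ends on different active boxes and meets no active box in between. Its endpoints are its {\em terminals}. There are finitely many transits; list them chronologically, the $i$th running from $a_i$ to $b_i$ for $1\le i\le M$. Then $b_i$ and $a_{i+1}$ lie on the same box, and every active box carries a terminal.

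Distinct boxes are at least $\kappa\rho$ apart, and active boxes are not irregular. This has two consequences.
\begin{itemize}
\item[(T1)] If $a$ is a terminal of a transit, then no other transit meets $D(a,\delta_1)$.
\item[(T2)] If a transit $B[u,v]$ is within $\delta_3$ of an active box at time $\sigma$, then $B[u,\sigma]\subset D(B(u),2\delta_2)$ or $B[\sigma,v]\subset D(B(v),2\delta_2)$.
\end{itemize}

\noindent{\em Outside the boxes.}
Let $B[u,v]$ be the $i$th transit. By (T2) there are rationals $s<t$ in $(u,v)$ such that $B[u,s]\subset D(a_i,3\delta_2)$ and $B[t,v]\subset D(b_i,3\delta_2)$, while $B[s,t]$ stays more than $\delta_3$ away from all active boxes. Follow an arc in $B[u,s]$ from $a_i$ until it first meets $A_{s,t}$, do the same in $B[t,v]$ from $b_i$, and join these two end parts along $A_{s,t}$. This gives an arc $A_i$ from $a_i$ to $b_i$.

By (T1), the end parts of $A_i$ meet no other $A_j$. A finite union of totally disconnected compact sets is totally disconnected, so (\ref{eq:td}) shows that Lemma \ref{lem:uncross} applies. Use it with $\eta<\delta_3/2$ so small that the end parts are unchanged, and call the resulting disjoint arcs the {\em outer arcs}. They avoid the interiors of the active boxes. Moreover,
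\begin{equation}\label{eq:outer}
\begin{array}{c}
\mbox{a point of an outer arc within $\delta_3/2$ of an active box}\\
\mbox{is within $3\delta_2$ of an endpoint of that same arc.}
\end{array}
\end{equation}

\noindent{\em Inside the boxes.}
Add an extra terminal on the boundary of the box of $a_1$, at distance $\delta_1/3$ from $a_1$, and join it to $a_1$ by an abstract edge. Do the same for $b_M$. All terminals are now at least $\delta_1/3$ apart, and on each active box they are paired by abstract edges. These edges and the outer arcs form a single path. Applying Lemma \ref{lem:chords} to one box after another, we make all the pairings non-crossing.

Fix an active box $Q$. Identify the frame between $\partial Q$ and the core with the cylinder $(\R/\rho\Z)\times[0,\rho]$, with $\partial Q$ at height $0$ and the two ports antipodal at height $\rho$. This can be done with bi-Lipschitz constant $C$. Number the terminals $1,\dots,2N$ in cyclic order; here $N\le Ck^{60}$.

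For a pair $i<j$ with $i\ne1$, draw a path that rises from $i$ to height $\rho(j-i)/(8N)$, passes horizontally over the terminals $i,\dots,j$, and descends to $j$. None of these paths passes over terminal $1$ or its partner. From those two terminals, rise to height $\rho/2$ and continue along straight lines to the two ports, so that both cyclic gaps between the lines vary linearly and the horizontal displacements are at most $2\rho$.

The paths just drawn are at mutual distance at least $c\rho k^{-60}$. A point on one of them within $11h$ of $\partial Q$, or of the core, is within $Ch$ of an endpoint of that path on $\partial Q$, or on the core, respectively. Push these paths into $X$ and call the results the {\em inner paths}. Since $Q$ contains a good point, no point moves by more than $h$. In particular the inner paths are pairwise disjoint. The points $a_i,b_i$ lie in $X$ and do not move.

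Suppose that an inner path meets an outer arc at $z$. Then $z$ is within $Ch$ of a terminal of the inner path. By (\ref{eq:outer}), it is also within $3\delta_2$ of an endpoint of the outer arc. As $Ch+3\delta_2<\delta_1/3$, these two terminals coincide.

We have thus obtained a single chain of outer arcs, inner paths and cores, in which each active core occurs exactly once, and in which outer arcs and inner paths meet only if they are consecutive. Cut the chain at the cores and discard the two end portions. The remaining portions are the paths $\lambda_i$. Property (ii) holds because $Ch<w_0/2$.
\done

\noindent{\bf Proof of Theorem \ref{thm:main}(a) completed:}
Call the cores {\em cells\/} of generation $0$. A cell of generation $j$, of side $\ell_j$, has four children, obtained by shrinking each of its quadrants about its center by the factor $1-\kappa_j$, where $\kappa_j=\kappa/(j+1)^2$. Thus $2^{-j-1}\rho\le\ell_j\le2^{-j}\rho$. Let $K_j$ be the union of all cells of generation $j$, and let $K=\bigcap_jK_j$. Put $w_j=\kappa_j\ell_j/12$, which agrees with the earlier $w_0$. Since $k$ is large,
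\begin{equation}\label{eq:small}
\varphi(2\ell_j)\le w_{j+1}/10\quad\mbox{for all }j\ge0.
\end{equation}

Consider a cell of generation $j$, with coordinates $[0,\ell]^2$, and write $w=w_j$. Order its children as upper left, upper right, lower left, lower right. We join the left port of the cell to its right port through the children, entering each by its left port and leaving by its right port. This takes five connectors, made of axis-parallel segments. The first has its vertical part on the line $x=w$, and the fifth on $x=\ell-w$. The second and fourth are horizontal. The third runs down $x=\ell-2w$, along $y=\ell/2$, and down $x=2w$.

Give the five connectors and four children equal parameter intervals, and repeat the construction inside the children. In each core we get a path $\alpha$ from port to port. It has nowhere dense image and passes through every point of $K$ in the core. For each cell $S$ of generation $j$:
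\begin{itemize}
\item[(C1)] any two of its nine pieces that are not consecutive are at distance at least $w_j$;
\item[(C2)] during the parameter interval of $S$, the path stays in $S$ at distance at least $w_j$ from $\partial S$, except on an initial and a final segment of length $w_j$.
\end{itemize}

Take an active core and push $\alpha$ into $X$, obtaining $g$. If $\alpha(u)$ is a good point lying in $K$, then $g(u)=\alpha(u)$, and we claim that
\begin{equation}\label{eq:cut}
g(s)\ne g(t)\quad\mbox{whenever } s<u<t.
\end{equation}
Let $S$ be the smallest cell whose interval contains $s$ and $t$, and let $j$ be its generation. Let $S'$ be the child of $S$ whose interval contains $u$. If neither $s$ nor $t$ is in the interval of $S'$, then $|\alpha(s)-\alpha(t)|\ge w_j$ by (C1).

Otherwise exactly one of them is, say $t$; the other case is symmetric. Since $t>u$, property (C2) shows that $\alpha(t)$ is either at distance at least $w_{j+1}$ from $\partial S'$, or within $w_{j+1}$ of the right port of $S'$. The point $\alpha(s)$ is not in the interior of $S'$, and by (C1) it is at distance at least $w_j\ge2w_{j+1}$ from that port.

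In all cases $|\alpha(s)-\alpha(t)|\ge w_{j+1}$. Since $S$ contains a good point, pushing moves each of $\alpha(s),\alpha(t)$ by at most $\varphi(2\ell_j)$. Now (\ref{eq:small}) gives (\ref{eq:cut}).

Next we assemble the pieces. In $S_i$, run $\alpha$ from $p_i^-$ to $p_i^+$, extend it by straight segments to the adjoining ends of $\lambda_{i-1}$ and $\lambda_i$ (where these exist), and push the result into $X$. This gives a path $g_i$ within $2h$ of $S_i$. From now on let $g$ be the concatenation of
\[
g_1,\ \lambda_1,\ g_2,\ \dots,\ \lambda_{m-1},\ g_m .
\]
By Proposition \ref{prop:links}, only consecutive members of this list can meet. Furthermore, $\lambda_{i-1}$ can meet $g_i$ only within $w_0/2$ of $p_i^-$, and the pushed initial segment of $g_i$ also lies there. By (C2), once $\alpha$ has passed a point of $K$, the path $g_i$ stays at distance at least $w_0-h$ from $p_i^-$. The symmetric statements hold at $p_i^+$. Hence (\ref{eq:cut}) holds for the whole concatenation.

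For $u$ as in (\ref{eq:cut}), the image of $g$ is the union of two compact sets that meet only at $g(u)$, one containing each end of $g$. Let $\Gamma$ be any arc in the image of $g$ that joins its two ends. Then $\Gamma$ contains $g(u)$. Thus $\Gamma$ contains every good point that lies in $K$ and in an active box.

The complement of $K$ consists of two $\rho$-periodic families of strips, one vertical and one horizontal, each of density at most $4\kappa$. Hence $\P[B(t)\notin K]\le10\kappa$ for $t\ge\kappa$. Let $T$ be the measure of the set of $t\in[0,1]$ at which $B(t)$ is not good, or not in $K$, or not in an active box. Lemmas \ref{lem:good} and \ref{lem:regular} give
\begin{equation}\label{eq:loss}
\E T\le 2\kappa+10\kappa+Ck^{-1/3}\le13\kappa .
\end{equation}
So with probability at least $1-\sqrt\kappa$, the motion spends time at least $1-13\sqrt\kappa$ on $\Gamma$. Letting $\kappa\to0$ proves (a).
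\done

\noindent{\bf Proof of Theorem \ref{thm:main}(b) completed:}
Couple the walks with $B$ so that $B_n\to B$ uniformly on $[0,1]$ a.s. We first check that a.s.\ every path in $X$ can be imitated by the walk:
\begin{itemize}
\item[(I)] If $\lambda$ is a path in $X$ from $B(s)$ to $B(t)$ and $\eta>0$, then for all large $n$ there is a path in $X_n$ from $B_n(s)$ to $B_n(t)$ inside the $\eta$-neighborhood of $\lambda$.
\end{itemize}
Divide $[0,1]$ into rational intervals whose images under $B$ have diameter less than $\eta/2$. Among the images that meet $\lambda$ there is a chain from $B(s)$ to $B(t)$ in which consecutive members intersect. It therefore suffices to show, for fixed disjoint intervals $I<I'$, that if $B(I)$ meets $B(I')$ then a.s.\ $B_n(I)$ meets $B_n(I')$ for all large $n$.

The first time $\sigma\in I'$ at which $B$ hits $B(I)$ is a.s.\ not the right endpoint of $I'$, since $B(I)$ has zero area. By scaling and Blumenthal's law, immediately after $\sigma$ the motion encircles $B(\sigma)$ in arbitrarily small annuli, by crossing four overlapping rectangles lengthwise with room to spare. Such a circuit survives small uniform perturbations, and $B(I)$ crosses these annuli. This proves (I).

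Let $J$ be the largest $j$ with $\ell_j\ge r_n$. Then $\ell_J\le3r_n$ and $w_J/m_n\to\infty$. Modify $\alpha$ in every cell $S$ of generation $J$ that contains a good site, as follows. The sites of $S$ at distance at least $2w_J$ from $\partial S$ form a rectangular array. Go horizontally from the left port to the first column, and along that column to its lower end. Snake through the whole array, column by column. Then go along the last column to the height of the ports, and horizontally to the right port. Property (C2) still holds for $S$.

Push the modified path into $X_n$, in any active core that contains a good site. Let $u$ be a time at which a snake visits a site of $K_{J+1}$, and let $S$ be the cell of that snake. We claim that (\ref{eq:cut}) holds again.

If $s$ and $t$ are not both in the interval of $S$, the previous proof applies unchanged, since it uses only cells of generation at most $J$. Suppose that they are. All lattice edges in and next to $S$ belong to $X_n$. So pushing fixes the snake, and moves the two horizontal segments by at most $2m_n$. The snake is self-avoiding, and sites of $K_{J+1}$ are at distance at least $3w_J$ from $\partial S$, hence far from the first and last columns. The claim follows.

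Now use (I) to imitate the paths $\lambda_i$, with $\eta$ less than $h$ and less than a third of the smallest distance between them. In active cores that contain a good site, use the modified $\alpha$, extended by straight segments and pushed into $X_n$. In the remaining active cores, imitate $g_i$. The path used for $S_i$ stays within $3h$ of $S_i$, so the assembly argument of part (a) applies. We conclude that a.s., for all large $n$, there is a self-avoiding path $\Gamma_n$ in the trace graph of the walk that contains every good site of $K_{J+1}$ in an active core.

The strips that make up the complement of $K_{J+1}$ are much wider than $m_n$. Hence $\P[B_n(i/n)\notin K_{J+1}]\le20\kappa$ for $\kappa n\le i\le n$. By Lemma \ref{lem:good}, the expected fraction of times $i\le n$ at which the walk is not at a good site of $K_{J+1}$ is at most $23\kappa$. The fraction of times spent outside the active cores has upper limit at most $T$, because $B$ spends no time on their boundaries. By (\ref{eq:loss}) and Markov's inequality, for large $n$,
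\begin{equation}\label{eq:times}
\P\Bigl[\,\#\{i\le n: B_n(i/n)\notin\Gamma_n\}\le40\sqrt\kappa\,n\Bigr]\ge1-3\sqrt\kappa .
\end{equation}

It remains to pass from times to sites. Let $v=\lfloor\kappa^{1/4}\log n\rfloor$. On the event in (\ref{eq:times}), the path $\Gamma_n$ misses at most $40\kappa^{1/4}n/\log n$ of the sites that are visited more than $v$ times. The first return time $\tau$ of the walk satisfies $\P[\tau>j]=O(1/\log(j+2))$. Decomposing at the first visit to a site, we see that the expected number of sites visited between $1$ and $v$ times is at most
\[
\sum_{i=0}^n\P[\tau>i]\cdot v\,\P\Bigl[\tau>\frac{n-i}{v}\Bigr]\le C_0\,\kappa^{1/4}\frac{n}{\log n},
\]
where $C_0$ is an absolute constant. Since $\kappa$ is arbitrary, $(R_n-L_n)\log n/n\to0$ in probability. Together with the theorem of Dvoretzky and Erd\H{o}s, this proves (b).
\done

\section{Proof of Lemma 1.2}

We begin by showing that multiple points are never bottlenecks. The first moment argument is the one used to exclude double cut points, which goes back to Burdzy and Lawler (1990). Shiraishi (2026) uses a related fact to reroute curves around double points in three dimensions.

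\begin{lem}\label{lem:detour}
Almost surely, if $x$ is a multiple point of $B|_{[0,1]}$ and $U$ is a neighborhood of $x$, then any two points of $X\setminus\{x\}$ close enough to $x$ are joined by a path in $(X\cap U)\setminus\{x\}$.
\end{lem}

\pf
Split four independent Brownian motions, started anywhere in the unit disc, into two nonempty groups. Then for $t\ge1$,
\begin{equation}\label{eq:lsw}
\P[\mbox{the two groups have disjoint traces up to time } t]\le Ct^{-1.3}.
\end{equation}
Indeed, the probability is at most $t^{-\xi/2+o(1)}$, where the intersection exponent $\xi$ is either $\xi(2,2)=35/12$ or $\xi(1,3)=(13+\sqrt{73})/8$ (Lawler, Schramm and Werner 2001, 2002). Both exceed $2.6$. The bound is uniform in the starting points because the hitting distributions on the circle of radius $2$ have bounded densities.

A {\em ray\/} at $x$ is the restriction of $B$ to an interval $(t,t+\tau]$ or $[t-\tau,t)$ on which $B\ne x$, where $B(t)=x$. Rays on the same side of the same $t$ are identified. We claim that a.s.\ no four rays at a common point split into two nonempty groups with disjoint images.

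Suppose that four such rays are based at times $t_1<\dots<t_j$, where $2\le j\le4$. For some rational $\tau>0$, the rays have length at least $2\tau$, and the $t_i$ are at least $4\tau$ apart. Let $\eps$ be small, put $\eps'=\eps\log(1/\eps)$, and round each $t_i$ to $s_i\in\eps^2\Z$. In each ray keep only the part over $[s_i+2\eps^2,s_i+\tau]$ or $[s_i-\tau,s_i-2\eps^2]$. The two groups are still disjoint. By L\'evy's modulus of continuity, all the points $B(s_i)$ and $B(s_i\pm2\eps^2)$ are within $2\eps'$ of $B(s_1)$.

Fix $s_1,\dots,s_j$. Given the increments of $B$ in the windows $[s_i-\tau,s_i+\tau]$, the offsets $B(s_i)-B(s_1)$, $2\le i\le j$, have a joint density bounded in terms of $\tau$. Integrating over the offsets and using (\ref{eq:lsw}), we find that the configuration just described has probability at most $C_\tau(\eps')^{2(j-1)+2.6}$. There are $O(\eps^{-2j})$ choices of the $s_i$. Letting $\eps\to0$ proves the claim.

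Now let $x$ be a multiple point; a.s.\ it is neither $B(0)$ nor $B(1)$. It has at least four rays: one before the first visit, one after the last visit, and the two ends of an excursion in between. By the claim, all rays at $x$, shortened so as to lie in $U$, belong to the same path component of $(X\cap U)\setminus\{x\}$. Finally, if $B(s)$ is close to $x$, then by compactness $s$ is close to $B^{-1}(x)$. So every point of $X\setminus\{x\}$ close enough to $x$ lies on a ray contained in $U$.
\done

The next lemma is a form of the theorem of Robertson and Seymour (1986) on disjoint paths across a disc. We include a short proof.

\begin{lem}\label{lem:rs}
Let $G$ be a finite graph drawn in a closed disc. Suppose that it meets the boundary only in vertices of degree one, called terminals, and let $\pi$ be a non-crossing pairing of the terminals. Assume that for every division of the terminals into two cyclic intervals, $G$ has at least as many disjoint paths between them as there are pairs of $\pi$ between them. Then the pairs of $\pi$ can be joined by disjoint paths in $G$.
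\end{lem}

\pf
Draw the pairs of $\pi$ as chords in a second disc. The resulting regions are the vertices of a tree $\mathcal T$ whose edges are the chords. Label each boundary arc between consecutive terminals by its region.

Call two faces of $G$ in the disc adjacent if they share a vertex, and let $d$ be the resulting graph distance. Suppose that two boundary arcs lie on faces at distance $q$. They are then joined by a curve that meets $G$ in at most $q$ points. By the hypothesis, at most $q$ chords separate the two arcs, so their labels are at distance at most $q$ in $\mathcal T$.

The labels thus define a $1$-Lipschitz map from the boundary faces to $\mathcal T$. Extend it to the other faces one at a time. For a new face $F$, consider the balls of radius $d(F,F')$ around the labels of the faces $F'$ already treated. They intersect pairwise, so, being subtrees of a tree, they have a common vertex. Use it as the label of $F$.

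The labels around any vertex of $G$ are pairwise at distance at most $1$, so they lie on a single edge of $\mathcal T$. For a chord $e$, let $G_e$ consist of the edges of $G$ whose two sides are labeled by the two ends of $e$. The graphs $G_e$ are pairwise vertex-disjoint. The only vertices of odd degree in $G_e$ are the two terminals of $e$, so these are joined by a path in $G_e$.
\done

We also need Menger's theorem in its topological form, due to N\"obeling and Zippin (see Whyburn 1948). Let $P,P'$ be disjoint closed subsets of a compact, locally connected metric space. If every set of fewer than $q$ points is avoided by some path from $P$ to $P'$, then there are $q$ disjoint arcs from $P$ to $P'$.

\medskip
\noindent{\bf Proof of Lemma \ref{lem:uncross} completed:}
We work on the event of Lemma \ref{lem:detour}. The set $Z$ is compact and totally disconnected. It is therefore covered by the interiors of finitely many disjoint closed Jordan domains $\Delta$, each of which meets $Z$, has diameter less than $\eta$, and contains none of the $a_i,b_i$.

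For each $\Delta$, only finitely many components of the sets $A_i\cap{\rm int}\,\Delta$ meet $Z$. Call their closures the {\em crossings\/} of $\Delta$, and their endpoints its terminals. We may assume that all these endpoints are distinct. To arrange this, identify $\Delta$ with the unit disc and shrink it slightly, to a radius that is not a local maximum value of the radial coordinate along any $A_i$. Only countably many radii are excluded.

Removing the interiors of all the crossings from their arcs leaves finitely many disjoint arcs that miss $Z$. Call them the {\em fixed arcs}. The fixed arcs, the crossings and the abstract edges $b_ia_{i+1}$ are the edges of a path from $a_1$ to $b_M$. Apply Lemma \ref{lem:chords} to the crossings of each $\Delta$ in turn. This yields a non-crossing pairing $\pi_\Delta$ of its terminals. It suffices to realize each $\pi_\Delta$ by disjoint arcs in $X\cap\Delta$ that meet the fixed arcs only at terminals.

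Fix $\Delta$. Cover $B^{-1}(Z\cap\Delta)$ by the interiors of finitely many closed time intervals, so short that their images lie in ${\rm int}\,\Delta$ and miss the fixed arcs. Let $Y$ be the union of these images and the crossings of $\Delta$. Then $Y$ is compact and locally connected. It contains a neighborhood in $X$ of each point of $Z\cap\Delta$, and near each terminal it consists of a single arc.

Divide the terminals into two cyclic intervals $P$ and $P'$, and let $q$ be the number of crossings that join them. By Lemma \ref{lem:chords}, at most $q$ pairs of $\pi_\Delta$ join them. Let $F$ be a set of fewer than $q$ points. A point outside $Z$ lies on at most one crossing, so one of the $q$ crossings meets $F$ only in points of $Z$. Lemma \ref{lem:detour} provides a detour in $Y\setminus F$ around each of these points. By Menger's theorem, $Y$ contains $q$ disjoint arcs from $P$ to $P'$.

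Choose such a family of arcs for every division. Their union need not be a finite graph, but it contains one that serves equally well. Indeed, let $G\subset Y$ be a finite graph, let $A\subset Y$ be an arc with both ends in $G$, and let $\theta>0$. Cut $A$ into finitely many subarcs, so small that any two points of $G$ on the same subarc are joined in $G$ by a path of diameter less than $\theta$. In each subarc that meets $G$, replace the part between its first and last points in $G$ by such a path. Adding the remaining parts of $A$ to $G$ gives a finite graph. This graph joins the ends of $A$ within the $\theta$-neighborhood of $A$.

Start from the set of terminals, and apply this step to all the crossings and all the chosen arcs. Take $\theta$ so small that disjoint arcs are replaced by disjoint paths. The resulting graph $G\subset Y$ satisfies the hypotheses of Lemma \ref{lem:rs} for $\pi_\Delta$, and that lemma supplies the required arcs.
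\done

\section{Concluding remarks}
\begin{enumerate}
\item One cannot take $\eps=0$ in Theorem \ref{thm:main}(a). An arc of full occupation time would be closed and dense in $X$, hence equal to $X$, whereas $X$ separates the plane.

\item The occupation measure of $B$ is a constant multiple of the Hausdorff measure on $X$ with gauge $r^2\log(1/r)\log\log\log(1/r)$; see Taylor (1964). Theorem \ref{thm:main}(a) is therefore a statement about the set $X$ alone: its exact Hausdorff measure is the supremum of the measures of the arcs it contains.

\item The proof of Lemma \ref{lem:uncross} relies on compactness and gives no rate in Theorem \ref{thm:main}(b). What is the order of $R_n-L_n$?

\item The opposite extremal problem, to find the least dimension of an arc in $X$ (Burdzy 1990), is not touched by our method. The corresponding graph distance exponent exists by B\"aumler and Hutchcroft (2026), but its value in the plane is unknown.
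\end{enumerate}

\section*{References}
{\small
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\item B\"aumler, J. and Hutchcroft, T. (2026). On self-similar random quotients of the line. arXiv:2610.39953.
\item Burdzy, K. (1989). Cut points on Brownian paths. {\em Ann. Probab.} {\bf 17}, 1012--1036.
\item Burdzy, K. (1990). Percolation dimension of fractals. {\em J. Math. Anal. Appl.} {\bf 145}, 282--288.
\item Burdzy, K. (1995). Labyrinth dimension of Brownian trace. {\em Probab. Math. Statist.} {\bf 15}, 165--193.
\item Burdzy, K. and Lawler, G. F. (1990). Non-intersection exponents for Brownian paths II: Estimates and applications to a random fractal. {\em Ann. Probab.} {\bf 18}, 981--1009.
\item Dvoretzky, A. and Erd\H{o}s, P. (1951). Some problems on random walk in space. {\em Proc. Second Berkeley Symp. Math. Statist. Probab.}, 353--367.
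\item Kenyon, R. (2000). The asymptotic determinant of the discrete Laplacian. {\em Acta Math.} {\bf 185}, 239--286.
\item Lawler, G. F. (1993). On the covering time of a disc by simple random walk in two dimensions. {\em Seminar on Stochastic Processes 1992}, Birkh\"auser, 189--207.
\item Lawler, G. F. and Limic, V. (2010). {\em Random Walk: A Modern Introduction.} Cambridge University Press.
\item Lawler, G. F., Schramm, O. and Werner, W. (2001). Values of Brownian intersection exponents II: Plane exponents. {\em Acta Math.} {\bf 187}, 275--308.
\item Lawler, G. F., Schramm, O. and Werner, W. (2002). Analyticity of intersection exponents for planar Brownian motion. {\em Acta Math.} {\bf 189}, 179--201.
\item Osgood, W. F. (1903). A Jordan curve of positive area. {\em Trans. Amer. Math. Soc.} {\bf 4}, 107--112.
\item Robertson, N. and Seymour, P. D. (1986). Graph minors VI: Disjoint paths across a disc. {\em J. Combin. Theory Ser. B} {\bf 41}, 115--138.
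\item Shiraishi, D. (2026). Graph distance and percolation dimension of three-dimensional Brownian motion. arXiv:2610.32137.
\item Taylor, S. J. (1964). The exact Hausdorff measure of the sample path for planar Brownian motion. {\em Proc. Cambridge Philos. Soc.} {\bf 60}, 253--258.
\item Whyburn, G. T. (1942). {\em Analytic Topology.} Amer. Math. Soc. Colloquium Publications {\bf 28}.
\item Whyburn, G. T. (1948). On $n$-arc connectedness. {\em Trans. Amer. Math. Soc.} {\bf 63}, 452--456.
\item Zhan, D. (2012). Loop-erasure of plane Brownian motion. arXiv:1001.3189.
\end{list}}

\end{document}
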